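\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defin}[thm]{Definition}

\title[Critical norm for mean curvature flow]{Blow-up of the critical curvature norm and multiplicity one for the mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

We study the mean curvature flow
\begin{equation}\tag{MCF}
\begin{cases}
\partial_tF=\Delta_{M_t}F, & (p,t)\in M\times[0,T),\\
F(\cdot,0)=F_0,
\end{cases}
\end{equation}
where $F_0$ is a smooth embedding of a closed $n$-manifold in $\R^{n+1}$ and $M_t=F(M,t)$. The hypersurfaces stay embedded. The maximal time $T$ is finite, and the second fundamental form $A$ is unbounded as $t\uparrow T$ \cite{H84}.

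The norm of $A$ in $L^q_tL^p_x$ is scale invariant when $\frac np+\frac2q=1$. If $q<\infty$, it must be infinite on $[0,T)$; see Le--Sesum \cite{LS1}, \cite{LS2} and Xu--Ye--Zhao \cite{XYZ}. These norms, when finite, are small on short time intervals. This is no longer so at the endpoint $p=n$, $q=\infty$. Smallness of $\int|A|^n$ still gives regularity (see Ecker \cite{E95}), but boundedness does not, as the round sphere shows. To our knowledge it has remained open, for $n\ge3$, whether such a self-similar collapse is the only exception. The corresponding endpoint problem was solved by Escauriaza--Seregin--\v Sver\'ak \cite{ESS} for the Navier--Stokes equations, and by Miura--Takahashi \cite{MT} for the supercritical semilinear heat equation.

For (MCF) there is an obstacle that backward uniqueness does not detect. A blow-up limit could be a hyperplane covered several times, produced by sheets joined through small catenoidal necks. Each neck adds only a fixed amount to $\int|A|^n$. Ilmanen's multiplicity one conjecture \cite{I} asserts that multiple covers never occur. It is known for mean convex flows (White \cite{W00}). For $n=2$ it was proved by Bamler--Kleiner \cite{BK}, after work of Li--Wang \cite{LW} under a Type I bound on the mean curvature. For $3\le n\le6$, Han \cite{Han} has treated flows with bounded mean curvature and Morse index.

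We settle the endpoint problem:

\begin{thm}\label{t:main}
Let $n\ge3$ and let $M$ be connected. Then exactly one of the following holds.
\begin{enumerate}[i$)$]
\item $\displaystyle\limsup_{t\uparrow T}\int_{M_t}|A|^n=+\infty$.
\item $M_t$ shrinks to a point $x_0$, and $(T-t)^{-1/2}(M_t-x_0)$ converges smoothly to a closed embedded self-shrinker.
\end{enumerate}
\end{thm}

The estimate behind this result proves multiplicity one under a much weaker hypothesis. Let
\[
\rho_{x_1,t_1}(x,t)=\bigl(4\pi(t_1-t)\bigr)^{-n/2}\exp\Bigl(-\frac{|x-x_1|^2}{4(t_1-t)}\Bigr),
\]
and for $K>0$ and $0<r^2<t_1\le T$ define the scale invariant quantity
\begin{equation}\label{e:D}
D_K(x_1,t_1;r)=\int_0^{t_1-r^2}\int_{M_t\cap\{|A|>K/r\}}|A|^2\rho_{x_1,t_1}\,d\cH^n\,dt .
\end{equation}

\begin{thm}\label{t:mult}
Let $n\ge2$, $x_0\in\R^{n+1}$ and $r_i\downarrow0$. Assume that $\sup_iD_K(x_0,T;r_i)<\infty$ for some $K>0$. Then every tangent flow at $(x_0,T)$ obtained along a subsequence of the scales $r_i$ has multiplicity one.
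\end{thm}

The tangent flow is not assumed to be smooth. The hypothesis holds if the rescaled flow has bounded curvature in the Gaussian weighted $L^q$ for a single $q>2$, whatever the dimension. It is even enough to control the negative part of the scalar curvature (Corollary \ref{c:scal}).

Section 2 recalls the known results that we use. In Section 3 we introduce a function $\mu$, comparable to the reciprocal of the two-sided inscribed radius, and prove that $\log\mu$ is a subsolution of the heat equation wherever $|A|$ is small compared with $\mu$. The two-point method is due to Andrews \cite{A}, Andrews--Langford--McCoy \cite{ALM} and Brendle \cite{B}. Their inequality carries an error $|A|^2$ at every point, which is too large for our purpose. We remove it where $|A|\ll\mu$ by changing the shape of the touching ball near its far pole. In Section 4 we integrate against the backward heat kernel, and obtain Theorem \ref{t:mult} and an $\epsilon$-regularity theorem. The idea of estimating integrals of the logarithm of the separation between sheets comes from \cite{BK}. Sections 5 and 6 contain a rigidity theorem for tangent flows when $\int|A|^n$ is bounded. We first show that they are smooth, and then that they are compact or flat, using the unique continuation theorem of L.~Wang \cite{Wa}. Section 7 contains the proof of Theorem \ref{t:main} and two corollaries.

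We stress that the multiplicity one conjecture itself is not proved here, since we do not know that \eqref{e:D} is always bounded.

\section{A review of the monotonicity formula and blow-up limits}

Write $\Box=\partial_t-\Delta_{M_t}$. Let $\nu$ be a unit normal, let $h_{ij}=\ip{\partial_i\partial_jF}{\nu}$, and let $\lambda_1,\dots,\lambda_n$ be the principal curvatures. Then (\cite{H84}, \cite{E})
\begin{equation}\label{e:evol}
\Box F=0,\qquad \Box\nu=|A|^2\nu,\qquad \Box h^i_j=|A|^2h^i_j .
\end{equation}
For $\rho=\rho_{x_1,t_1}$, Huisken's identity \cite{H90} reads
\begin{equation}\label{e:hui}
(\partial_t+\Delta-H^2)\rho=-|V|^2\rho,\qquad V=\vec H+\frac{(x-x_1)^\perp}{2(t_1-t)} .
\end{equation}
Hence $\Theta(x_1,t_1;r)=\int_{M_{t_1-r^2}}\rho_{x_1,t_1}$ is nondecreasing in $r$, and there is $C_0=C_0(M_0)$ such that
\begin{equation}\label{e:area}
\cH^n(M_t\cap B_r(x))\le C_0r^n\quad\text{for all }x,\ r,\ t.
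\end{equation}

\begin{thm}[Local regularity, White \cite{W05}; see also \cite{E}]\label{t:white}
There are $\eta_0=\eta_0(n)\in(0,\frac14)$ and $c,C>0$, depending on $n$ and $C_0$, such that if $\Theta(x_1,t_1;r)\le1+\eta_0$, then:
\begin{enumerate}[i$)$]
\item $\Theta(x,t;\sigma)\le1+2\eta_0$ for $|x-x_1|\le2cr$, $t_1-4c^2r^2\le t\le t_1$ and $\sigma\le r/2$;
\item $|A|\le C/r$ on $M_t\cap B_{cr}(x_1)$ for $t_1-c^2r^2\le t<t_1$.
\end{enumerate}
\end{thm}

Here i) follows from monotonicity and \eqref{e:area}, and White's theorem deduces ii) from i). The interior estimates \cite{E} then bound all derivatives of $A$ on a smaller cylinder.

\begin{defin}\label{d:limit}
A \emph{limit flow} is a family of Radon measures $(m_t)_{t<0}$ for which there are $x_i\in\R^{n+1}$, $r_i\downarrow0$ and $t_i\le T$, $t_i\to T$, such that the area measures of
\[
M^i_t=r_i^{-1}\bigl(M_{t_i+r_i^2t}-x_i\bigr)
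\]
converge to $m_t$ for every $t<0$. If $(x_i,t_i)=(x_0,T)$ for all $i$, it is a \emph{tangent flow} at $(x_0,T)$.
\end{defin}

We write $\Theta_m$ for the Gaussian integrals of $m$. By \eqref{e:area}, they are the limits of those of $M^i$.

\begin{thm}[Ilmanen \cite{I}, White \cite{W97}]\label{t:tangent}
Every sequence $r_i\downarrow0$ has a subsequence that yields a tangent flow at $(x_0,T)$. The measure $m_t$ is the dilate of $m_{-1}$ by $\sqrt{-t}$, and $m_{-1}=\vartheta\,\cH^n\llcorner\Sigma$ is an integer rectifiable varifold with $\vec H=-x^\perp/2$.
\end{thm}

Multiplicity one means that $\vartheta=1$ almost everywhere on $\Sigma$. A smooth hypersurface with $\vec H=-x^\perp/2$ is a \emph{self-shrinker}. We need two uniqueness theorems.

\begin{thm}[Wang \cite{Wa}]\label{t:wang}
Let $\Sigma_1,\Sigma_2$ be smooth, connected, properly embedded self-shrinkers in $\R^{n+1}\setminus B_R$, with boundaries in $\partial B_R$. Assume that, as $\lambda\downarrow0$, $\lambda\Sigma_1$ and $\lambda\Sigma_2$ converge smoothly on compact subsets of $\R^{n+1}\setminus\{0\}$ to the same cone with smooth embedded link. Then $\Sigma_1=\Sigma_2$.
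\end{thm}

\begin{thm}[Schulze \cite{S}]\label{t:schulze}
If one tangent flow at $(x_0,T)$ is given by a smooth closed embedded self-shrinker with multiplicity one, then it is the only tangent flow at that point.
\end{thm}

\section{Two-point estimates}

Fix a smooth function $\beta$ on $[0,\frac\pi2]$ such that
\[
\beta=0\ \text{ on }[0,\tfrac\pi{16}],\qquad \beta(\theta)=\theta\ \text{ on }[\tfrac\pi4,\tfrac\pi2],\qquad 0\le\beta(\theta)\le\theta,\qquad 0\le\beta'\le2 .
\]
Define $\gamma$ by $\gamma(\theta)=2\cos\theta$ for $\theta\ge\frac\pi4$ and $\gamma'/\gamma=-\tan\beta$. Then $\gamma$ is constant on $[0,\frac\pi{16}]$, $\sqrt2\le\gamma\le2$ on $[0,\frac\pi4]$, and $\gamma\ge\sqrt2\cos\theta$ everywhere.

For distinct $x,y\in M_t$, let $\theta(x,y)\in[0,\frac\pi2]$ be the angle between the chord $xy$ and the normal line at $x$. Set
\begin{equation}\label{e:mu}
\mu(x,t)=\sup_{y\in M_t\setminus\{x\}}\frac{\gamma(\theta(x,y))}{|y-x|} .
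\end{equation}
With $2\cos\theta$ in place of $\gamma$, this would be the reciprocal of the two-sided inscribed radius.

\begin{lem}\label{l:mu}
\begin{enumerate}[i$)$]
\item $\log\mu$ is locally Lipschitz on $M\times[0,T)$ and semiconvex on each time slice.
\item $|\lambda_j|\le\mu$ for all $j$. At each point, either $\mu=\max_j|\lambda_j|$ or the supremum in \eqref{e:mu} is attained.
\item The two open balls of radius $1/(\sqrt2\,\mu(x,t))$ tangent to $M_t$ at $x$ do not meet $M_t$.
\end{enumerate}
\end{lem}

\begin{proof}
Near the diagonal, the quotient in \eqref{e:mu} is the larger of the two numbers $\pm2\ip{y-x}{\nu(x)}/|y-x|^2$. In a chart, let $y$ be the point obtained from $x$ by the displacement $\sigma\xi$, $|\xi|=1$. These expressions extend smoothly to $\sigma=0$, with values $\pm h(\xi,\xi)/g(\xi,\xi)$. Away from the diagonal the quotient is the maximum of two smooth functions, since $M_t$ is embedded and $\gamma$ is constant near $0$. Thus $\mu$ is locally the maximum of a family of functions that is compact in $C^2$. Also $\mu>0$, since $M_t$ lies in no hyperplane. This gives i) and ii).

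Finally, $\gamma\ge\sqrt2\cos\theta$ gives $|\ip{y-x}{\nu(x)}|\le\mu|y-x|^2/\sqrt2$, which is iii).
\end{proof}

\begin{prop}\label{p:sub}
There are $\delta\in(0,\frac12)$ and $C$, depending only on $n$, with the following property. Near any point of $M\times(0,T)$ there is a smooth function $w\le\log\mu$ such that, at that point, $w=\log\mu$ and
\begin{equation}\label{e:sub}
\Box w\le C|A|^2\,\mathbf 1_{\{|A|\ge\delta\mu\}} .
\end{equation}
\end{prop}

\begin{proof}
Let $x\in M_t$ be the point, and let $e_1,\dots,e_n$ be orthonormal principal directions at $x$. We are free to choose the sign of $\nu$.

\medbreak
\emph{Case 1: $\mu=\max_j|\lambda_j|$.} We may assume $\mu=\lambda_1$. Write $M_t$ as a graph over $T_xM_t$, and let $y$ be the point above $\sigma e_1$. The quotient in \eqref{e:mu} equals $\lambda_1+\frac13\sigma\nabla_1h_{11}+O(\sigma^2)$. It is at most $\lambda_1$ for both signs of $\sigma$, so $\nabla_1h_{11}=0$.

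Let $X$ be a local vector field on $M$, independent of time and of unit length at time $t$, such that at $x$
\[
X=e_1,\qquad \nabla_1X=\sum_{j\ge2}c_je_j,\qquad \nabla_jX=0\quad(j\ge2).
\]
Put $v=h(X,X)/g(X,X)$, so that $v\le\mu$. At our point, $\nabla_1v=0$, and $\nabla_jv=\nabla_jh_{11}=\nabla_1h_{1j}$ by the Codazzi equations. From \eqref{e:evol} and $\ip{\Delta X}{X}=-|\nabla X|^2$ we get
\[
\Box v=|A|^2v-4\sum_{j\ge2}c_j\nabla_jv+2\sum_{j\ge2}(\lambda_1-\lambda_j)c_j^2 .
\]
Now $\lambda_1-\lambda_j\le2v$. The choice $c_j=\nabla_jh_{11}/(2v)$ gives $\Box v\le|A|^2v-|\nabla v|^2/v$. Thus $w=\log v$ satisfies $\Box w\le|A|^2$. Since $|A|\ge\mu$ in this case, \eqref{e:sub} holds.

\medbreak
In the remaining cases the supremum is attained at some $y\ne x$. Put $z=y-x$, $\ell=|z|$, $\omega=z/\ell$ and $\theta=\theta(x,y)<\frac\pi2$, and choose $\nu$ with $\ip z\nu>0$. There is a unit vector $e\in T_xM_t$ with
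\[
\omega=\sin\theta\,e+\cos\theta\,\nu .
\]
Set $\omega'=\cos\theta\,e-\sin\theta\,\nu$, so that $e=\sin\theta\,\omega+\cos\theta\,\omega'$.

Consider the function
\[
U(z,\nu)=\log\gamma\bigl(\angle(z,\nu)\bigr)-\log|z| .
\]
It is smooth on $\{\ip z\nu>0\}$ and homogeneous of degree $0$ in $\nu$. Writing $\beta=\beta(\theta)$, we have $\nabla_zU=-(\omega+\tan\beta\,\omega')/\ell$. Since $y$ is a maximum point, $T_yM_t=(\nabla_zU)^\perp$. We can therefore define an isometry $J:T_xM_t\to T_yM_t$ by
\[
Je=-\sin\beta\,\omega+\cos\beta\,\omega',\qquad J=\mathrm{id}\ \text{ on }\{e,\nu\}^\perp .
\]
With $\varphi=(\theta-\beta)/2$,
\begin{equation}\label{e:v}
\zeta:=Je-e=2\sin\tfrac{\theta+\beta}2\,\bigl(-\cos\varphi\,\omega+\sin\varphi\,\omega'\bigr).
\end{equation}

Let $Y=\exp_y\circ J\circ\exp_x^{-1}$, for the metric at time $t$, viewed as a local map of $M$. Extend $z$ by $z(p,s)=F(Y(p),s)-F(p,s)$, and put $w=U(z,\nu)$. Then $w\le\log\mu$, with equality at our point. Since $Y$ takes normal coordinates to normal coordinates, at that point we have
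\begin{equation}\label{e:z}
\Box z=0,\qquad \partial_iz=\ip{e_i}{e}\zeta,\qquad \Box\nu=|A|^2\nu,\qquad \partial_i\nu=-\lambda_ie_i .
\end{equation}

\medbreak
\emph{Case 2: $\theta\ge\frac\pi4$.} This is the computation of \cite{B}. Put $P=\ip z\nu$. To second order at our point, $w=\log(2P)-2\log|z|$. Moreover $\mu=2P/\ell^2$, $\beta=\theta$, and $\partial_iz=-2\omega_i\omega$, where $\omega_i=\ip{\omega}{e_i}$. By \eqref{e:z},
\begin{gather*}
\frac{\partial_iP}{P}=-\frac{2\omega_i}{\ell}\Bigl(1+\frac{\lambda_i}\mu\Bigr),\qquad
\Box P=|A|^2P-4\sum_i\lambda_i\omega_i^2,\\
\Box\log|z|=\frac4{\ell^2}\sum_i\omega_i^2 .
\end{gather*}
Since $\Box\log P=\Box P/P+|\nabla P|^2/P^2$, we obtain
\[
\Box w=|A|^2-\frac4{\ell^2}\sum_i\omega_i^2\Bigl(1-\frac{\lambda_i^2}{\mu^2}\Bigr).
\]
By Lemma \ref{l:mu} ii), this is at most $|A|^2$. Also $4\ell^{-2}\sum_i\omega_i^2=\mu^2\tan^2\theta\ge\mu^2$. So if $|A|\le\mu/2$, then $\Box w\le\frac14\mu^2-\frac34\mu^2<0$. This proves \eqref{e:sub}.

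\medbreak
\emph{Case 3: $\theta<\frac\pi4$.} By \eqref{e:z} and the homogeneity of $U$ in $\nu$,
\begin{equation}\label{e:chain}
\Box w=-U_{zz}(\zeta,\zeta)-\sum_i\Bigl(2U_{z\nu}(\partial_iz,\partial_i\nu)+U_{\nu\nu}(\partial_i\nu,\partial_i\nu)\Bigr).
\end{equation}
In the basis $(\omega,\omega')$ of the plane spanned by $e$ and $\nu$,
\[
\ell^2U_{zz}=\begin{pmatrix}1&\tan\beta\\ \tan\beta&-1-\beta'\sec^2\beta\end{pmatrix}.
\]
The value of this form on $(-\cos\varphi,\sin\varphi)$ is
\[
\cos2\varphi-\tan\beta\sin2\varphi-\frac{\beta'\sin^2\varphi}{\cos^2\beta}
=\frac{\cos\theta\cos\beta-\beta'\sin^2\varphi}{\cos^2\beta}
\ge\frac12-2\sin^2\frac\pi8>\frac15 .
\]
By \eqref{e:v}, $U_{zz}(\zeta,\zeta)\ge\frac45\ell^{-2}\sin^2\frac\theta2$.

If $\theta\le\frac\pi{16}$, the sum in \eqref{e:chain} vanishes, because $\gamma$ is constant there. Hence $\Box w\le0$. If $\frac\pi{16}<\theta<\frac\pi4$, the sum is bounded by $C(|A|/\ell+|A|^2)$. Young's inequality and $\mu\le2/\ell$ then give
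\[
\Box w\le C|A|^2-c\mu^2,
\]
with $c,C>0$ depending only on $n$. This proves \eqref{e:sub} for small $\delta$.
\end{proof}

\section{An integral estimate; multiplicity one and $\epsilon$-regularity}

Let $\mu_0=\max_{M_0}\mu$.

\begin{prop}\label{p:int}
Assume that $0<r^2<t_1\le T$ and $K\ge\delta r\mu_0$. Then
\begin{equation}\label{e:int}
\int_{M_{t_1-r^2}}\log_+\Bigl(\frac{\delta r\mu}{K}\Bigr)\rho_{x_1,t_1}\le C(n)\,D_K(x_1,t_1;r).
\end{equation}
\end{prop}

\begin{proof}
Let $\Lambda=K/(\delta r)$ and $f=\log_+(\mu/\Lambda)$. Then $f=0$ at $t=0$. By Lemma \ref{l:mu}, $f$ is locally Lipschitz, and semiconvex in space. By the theorems of Rademacher and Alexandrov, for almost every $t$ and almost every point of $M_t$, $f$ has a time derivative and a second order expansion in space. The distributional Laplacian of $f$ is a measure, and it is at least the pointwise Laplacian.

At such a point $f$ is touched from below by $w-\log\Lambda$ if $\mu>\Lambda$, and by $0$ otherwise. Proposition \ref{p:sub} gives, almost everywhere,
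\[
\Box f\le C|A|^2\mathbf 1_{\{\mu>\Lambda,\ |A|\ge\delta\mu\}}\le C|A|^2\mathbf 1_{\{|A|>K/r\}} .
\]
Since $f\ge0$, \eqref{e:hui} shows that for almost every $t$
\[
\frac d{dt}\int_{M_t}f\rho=\int_{M_t}\bigl(\rho\,\partial_tf-f\Delta\rho-f|V|^2\rho\bigr)\le\int_{M_t}\rho\,\Box f .
\]
Integrating from $0$ to $t_1-r^2$ gives \eqref{e:int}.
\end{proof}

The set where $\mu$ is bounded consists locally of a single sheet. Let $\alpha_n$ be the volume of the unit ball of $\R^n$.

\begin{lem}\label{l:sheet}
Let $N$ be a closed embedded hypersurface, $R>0$, and $G=\{x\in N:\mu(x)\le1/(\sqrt2R)\}$. Then for all $a\in\R^{n+1}$ and $\sigma<R/3$,
\[
\cH^n(G\cap B_\sigma(a))\le\bigl(1-9\sigma^2/R^2\bigr)^{-n/2}\alpha_n\sigma^n .
\]
\end{lem}

\begin{proof}
Let $\nu$ be the outer normal of the domain bounded by $N$, and let $x,y\in G$. By Lemma \ref{l:mu} iii), the inner ball of radius $R$ at either point is disjoint from the outer ball at the other. Hence
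\[
|x-y\pm R(\nu(x)+\nu(y))|\ge2R .
\]
Adding the squares of these two inequalities gives $|\nu(x)-\nu(y)|\le|x-y|/R$.

Now let $x,y,y'\in G\cap B_\sigma(a)$. Then
\[
|\ip{y-y'}{\nu(x)}|\le\frac{|y-y'|^2}{2R}+\frac{|x-y|\,|y-y'|}{R}\le\frac{3\sigma}R|y-y'| .
\]
So the projection onto $\nu(x)^\perp$ maps $G\cap B_\sigma(a)$ injectively into a disc of radius $\sigma$. Its inverse has Lipschitz constant at most $(1-9\sigma^2/R^2)^{-1/2}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mult}]
Let $N_i=r_i^{-1}(M_{T-r_i^2}-x_0)$ converge to $m_{-1}=\vartheta\,\cH^n\llcorner\Sigma$. For large $i$, \eqref{e:int} gives
\[
\int_{N_i}\log_+(\delta\mu/K)\,e^{-|x|^2/4}\le C ,
\]
where $\mu$ now refers to $N_i$. Hence, for any open ball $B$ and $\Lambda>K/\delta$,
\[
\cH^n(N_i\cap B\cap\{\mu>\Lambda\})\le \frac{C_B}{\log(\delta\Lambda/K)} .
\]
Let $m^\Lambda\le m_{-1}$ be a subsequential limit of the area measures of $N_i\cap\{\mu\le\Lambda\}$. By Lemma \ref{l:sheet}, $m^\Lambda$ has upper $n$-density at most $1$ everywhere. Since $\Sigma$ is rectifiable, $m^\Lambda\le\cH^n\llcorner\Sigma$. Therefore
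\[
\int_{\Sigma\cap B}(\vartheta-1)\,d\cH^n\le(m_{-1}-m^\Lambda)(B)\le\frac{C_B}{\log(\delta\Lambda/K)} .
\]
Letting $\Lambda\to\infty$, we get $\vartheta=1$ almost everywhere.
\end{proof}

Taking $K$ small in \eqref{e:int}, we obtain a regularity criterion that involves one point and one radius.

\begin{thm}[$\epsilon$-regularity]\label{t:eps}
There are $K_0,\epsilon_0>0$, depending only on $n$ and $C_0$, such that if $\delta r\mu_0\le K_0$ and $D_{K_0}(x_1,t_1;r)\le\epsilon_0$, then
\[
\Theta(x_1,t_1;r)\le1+\eta_0/2 .
\]
In particular, the conclusions of Theorem \ref{t:white} hold.
\end{thm}

\begin{proof}
By scaling, take $r=1$. Let $G$ be the part of $M_{t_1-1}$ where $\mu\le2K_0/\delta$. By \eqref{e:int}, the integral of $\rho_{x_1,t_1}$ over the complement of $G$ is at most $C(n)\epsilon_0/\log2$.

Lemma \ref{l:sheet} applies to $G$ with $R=\delta/(2\sqrt2K_0)$. Use it on the balls $B_\sigma(x_1)$ with $\sigma\le\sqrt R$, and use \eqref{e:area} on the larger ones. Since $\rho_{x_1,t_1}$ is a decreasing function of $|x-x_1|$, this gives $\int_G\rho_{x_1,t_1}\le1+o(1)$ as $K_0\to0$. It remains to choose $K_0$ and $\epsilon_0$ small.
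\end{proof}

\section{Rigidity. Part 1: smoothness of tangent flows}

This section and the next are devoted to the following result.

\begin{thm}\label{t:rigid}
Let $n\ge3$ and let $M$ be connected. Assume that
\begin{equation}\label{e:L}
\int_{M_t}|A|^n\le L\quad\text{for all }t\in[0,T).
\end{equation}
Let $m$ be a nonzero tangent flow at $(x_0,T)$. Then $m_{-1}$ is the area measure, with multiplicity one, of either a hyperplane or a smooth closed embedded self-shrinker.
\end{thm}

We assume \eqref{e:L} throughout both sections. The rescaled flows $M^i$ of Definition \ref{d:limit} satisfy \eqref{e:area} and \eqref{e:L} with the same constants, and their values of $\mu_0$ tend to $0$.

Let $m$ be a limit flow and $t_1\le0$. Call $y$ \emph{regular at time $t_1$} if $\Theta_m(y,t_1;r)<1+\eta_0$ for some $r>0$. The regular points form an open set. At such a point, Theorem \ref{t:white} applies to $M^i$ for all large $i$. By ii) of that theorem, the convergence is smooth in a backward cylinder. By i), the limit has density less than $2$ there, so it is embedded and has multiplicity one. In particular, for $t_1<0$, Fatou's lemma gives:
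\begin{equation}\label{e:fatou}
\begin{gathered}
\text{on the regular set, $m_{t_1}$ is the area measure of a smooth}\\
\text{properly embedded hypersurface with }\textstyle\int|A|^n\le L .
\end{gathered}
\end{equation}

\begin{lem}\label{l:finite}
For every limit flow and every $t_1\le0$, only finitely many points fail to be regular at time $t_1$.
\end{lem}

\begin{proof}
Let $y_1,\dots,y_k$ be points at mutual distance at least $d>0$. At most one of them is at distance less than $d/2$ from a given $x$. Hence, with $\tau=t_1-t$,
\[
\sum_j\rho_{y_j,t_1}(x,t)\le(4\pi\tau)^{-n/2}\bigl(1+ke^{-d^2/(16\tau)}\bigr).
\]
On $\{|A|>K_0/r\}$ we have $|A|^2\le(r/K_0)^{n-2}|A|^n$. Thus each $M^i$ satisfies
\begin{align*}
\sum_jD_{K_0}(y_j,t_1;r)&\le L\Bigl(\frac r{K_0}\Bigr)^{n-2}\int_{r^2}^\infty(4\pi\tau)^{-n/2}\bigl(1+ke^{-d^2/(16\tau)}\bigr)d\tau\\
&\le C(n)LK_0^{2-n}+C(n,k,d)LK_0^{2-n}r^{n-2}.
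\end{align*}
Here we used $n\ge3$.

Fix $r$ so small that the last term is at most $1$, and suppose that $k\epsilon_0>C(n)LK_0^{2-n}+1$. Then for each $i$ there is $j$ with $D_{K_0}(y_j,t_1;r)\le\epsilon_0$. Along a subsequence, $j$ is constant. Theorem \ref{t:eps} gives $\Theta_m(y_j,t_1;r)\le1+\eta_0/2$, so that $y_j$ is regular.
\end{proof}

\begin{lem}\label{l:cone}
Let $\mathcal C$ be a smooth, properly embedded, dilation invariant hypersurface in $\R^{n+1}\setminus\{0\}$, with $\int_{\mathcal C}|A|^n<\infty$. Then $\mathcal C$ is empty or a punctured hyperplane.
\end{lem}

\begin{proof}
All dyadic annuli contribute the same amount to the integral, so $A=0$. The link of $\mathcal C$ is therefore a disjoint union of equators of $S^n$. Any two equators meet.
\end{proof}

\begin{prop}\label{p:smooth}
Let $m$ be a tangent flow. Then every point is regular at time $-1$. Consequently $m_{-1}$ is the area measure of a smooth properly embedded self-shrinker $\Sigma$ with $\int_\Sigma|A|^n\le L$.
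\end{prop}

\begin{proof}
Fix $y$. The varifold $m_{-1}$ has locally bounded mean curvature. Hence, for some $\sigma_k\downarrow0$, its dilates about $y$ by $\sigma_k^{-1}$ converge to a cone $\kappa$, possibly zero \cite{Si}.

Let $m^k_t$ be the measure $m_{-1+\sigma_k^2t}$, translated by $-y$ and dilated by $\sigma_k^{-1}$. Each $m^k$ is a limit flow. Now $m_{-1+\sigma_k^2t}$ is the dilate of $m_{-1}$ by the factor $(1-\sigma_k^2t)^{1/2}=1+O(\sigma_k^2)$. It follows that $m^k_t\to\kappa$ for every $t<0$.

We claim that the static flow $\kappa$ is a limit flow. A diagonal argument gives rescalings $M^i$ that converge to $\kappa$ at all rational $t<0$. For $0\le\phi\in C_c^2(\R^{n+1})$, \eqref{e:area} shows that $\int_{M^i_t}\phi-C_\phi t$ is nonincreasing in $t$, with $C_\phi$ independent of $i$. So the convergence holds for all $t<0$, which proves the claim.

The set of points that are not regular for $\kappa$ at time $-1$ is dilation invariant. By Lemma \ref{l:finite} it is contained in $\{0\}$. By \eqref{e:fatou}, Lemma \ref{l:cone} and \eqref{e:area}, $\kappa$ is zero or a hyperplane with multiplicity one. Therefore $\lim_k\Theta_m(y,-1;\sigma_k)\le1$, and $y$ is regular. The last assertion is \eqref{e:fatou}.
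\end{proof}

\section{Rigidity. Part 2: the final time slice and unique continuation}

Let $\Sigma\ne\emptyset$ be as in Proposition \ref{p:smooth}, and put $\Sigma_t=\sqrt{-t}\,\Sigma$.

\begin{lem}\label{l:end}
As $t\uparrow0$, $\Sigma_t$ converges smoothly and with multiplicity one, on compact subsets of $\R^{n+1}\setminus\{0\}$, either to the empty set or to a hyperplane through the origin.
\end{lem}

\begin{proof}
By self-similarity, $\Theta_m(\lambda y,0;\lambda r)=\Theta_m(y,0;r)$ for $\lambda>0$. So the set of points that are not regular at time $0$ is dilation invariant. By Lemma \ref{l:finite}, every $y\ne0$ is regular at time $0$.

Near such a $y$, Theorem \ref{t:white} bounds the curvature of $\Sigma_t$ and its derivatives up to $t=0$. In particular the velocity is bounded, so $\Sigma_t$ has a smooth limit $\mathcal C$ in $\R^{n+1}\setminus\{0\}$. By i) of the same theorem, $\mathcal C$ is embedded and has multiplicity one. It is dilation invariant, since $\lambda\Sigma_t=\Sigma_{\lambda^2t}$. By Fatou's lemma, $\int_{\mathcal C}|A|^n\le L$. Now apply Lemma \ref{l:cone}.
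\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rigid}]
Suppose first that $\Sigma$ has a compact component $\Sigma'$. The convergence of $M^i_{-1}$ is smooth near $\Sigma'$, so $M^i_{-1}$ has a component that is a small graph over $\Sigma'$. Since $M$ is connected, $\Sigma=\Sigma'$.

Otherwise every component of $\Sigma$ is unbounded. The limit in Lemma \ref{l:end} is then a hyperplane $\Pi$. For large $R$, $\Sigma\setminus B_R$ is therefore connected and asymptotic to $\Pi$. In particular, $\Sigma$ is connected. Since $\Pi$ is itself a self-shrinker, Theorem \ref{t:wang} gives $\Sigma\setminus B_R=\Pi\setminus B_R$. Self-shrinkers are real analytic, so $\Sigma=\Pi$.
\end{proof}

\section{The main theorem and some consequences}

\begin{proof}[Proof of Theorem \ref{t:main}]
If ii) holds, then $\int_{M_t}|A|^n$ converges, by scale invariance, and i) fails.

Conversely, assume that i) fails, so that \eqref{e:L} holds for some $L$. Choose $t_j\uparrow T$ and $y_j\in M_{t_j}$ with $|A|(y_j,t_j)\to\infty$ and $y_j\to x_0$. By Theorem \ref{t:white}, $\Theta(x_0,T;r)>1+\eta_0$ for all $r$. Hence a tangent flow at $(x_0,T)$ is neither zero nor a hyperplane with multiplicity one.

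By Theorem \ref{t:rigid}, it is a smooth closed embedded self-shrinker $\Sigma$ with multiplicity one. By Theorem \ref{t:schulze}, it is the only tangent flow at $(x_0,T)$. As in the proof of Theorem \ref{t:rigid}, along any sequence of times the whole of $(T-t)^{-1/2}(M_t-x_0)$ converges smoothly to $\Sigma$. This is ii).
\end{proof}

We end with two applications of Section 4. Neither assumes \eqref{e:L}, and both hold for $n\ge2$. Let $S=H^2-|A|^2$ be the scalar curvature of $M_t$, and let $S_-$ be its negative part.

\begin{cor}\label{c:scal}
Assume that, for some $p>1$,
\[
\limsup_{r\downarrow0}\ r^{2p-2}\int_0^{T-r^2}\int_{M_t}S_-^{\,p}\,\rho_{x_0,T}<\infty .
\]
Then every tangent flow at $(x_0,T)$ has multiplicity one. This applies in particular if $S\ge-C/(T-t)$, or if, for some $q>2$,
\[
\int_{M_t}|A|^q\rho_{x_0,T}\le C(T-t)^{-q/2}\quad\text{for all }t\in[0,T).
\]
\end{cor}

\begin{proof}
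Take $x_0=0$ and $\tau=T-t$, and let $V$ be as in \eqref{e:hui}. Then
\[
|A|^2\le H^2+S_-\le2|V|^2+\frac{|x|^2}{2\tau^2}+S_- .
\]
At least one of the three terms on the right is no smaller than $|A|^2/3$. Hence
\[
|A|^2\mathbf 1_{\{|A|>1/r\}}\le6|V|^2+Cr^2\frac{|x|^4}{\tau^4}+Cr^{2p-2}S_-^{\,p}.
\]
By \eqref{e:hui}, $\int_0^T\int|V|^2\rho_{0,T}<\infty$. By \eqref{e:area}, $\int|x|^4\rho_{0,T}\le C\tau^2$, and $r^2\int_{r^2}^\infty\tau^{-2}d\tau=1$. Thus $D_1(0,T;r)$ is bounded as $r\to0$, and Theorem \ref{t:mult} applies.

The first special case is immediate. For the second, use $S_-\le|A|^2$ and take $p=q/2$.
\end{proof}

The last statement is a partial regularity theorem in the style of Caffarelli--Kohn--Nirenberg \cite{CKN}. For $q=2$, see Ecker \cite{E13}. Call $x_0$ \emph{singular} if $|A|$ is unbounded in every neighborhood of $(x_0,T)$.

\begin{cor}\label{c:ckn}
Let $2<q\le n+2$ and $\int_0^T\int_{M_t}|A|^q<\infty$. Then the set of singular points has $\cH^{n+2-q}$ measure zero.
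\end{cor}

\begin{proof}
Put
\[
a(x_0,\sigma)=\sigma^{q-n-2}\int_{(T-\sigma^2)_+}^T\int_{M_t\cap B_\sigma(x_0)}|A|^q .
\]
The integral of $|A|^q$ over $[T-\sigma^2,T)$ tends to $0$ with $\sigma$. By Vitali's covering lemma, $a(x_0,\sigma)\to0$ as $\sigma\to0$ for every $x_0$ outside a set of $\cH^{n+2-q}$ measure zero. For such $x_0$, $a(x_0,\cdot)$ is also bounded on $(0,\infty)$.

Since $\rho_{x_0,T}\le C(|x-x_0|+\sqrt{T-t})^{-n}$, a dyadic decomposition gives
\[
D_{K_0}(x_0,T;r)\le CK_0^{2-q}\sum_{j\ge1}2^{-j(q-2)}a(x_0,2^jr).
\]
The right-hand side tends to $0$ with $r$, by dominated convergence. By Theorem \ref{t:eps}, $x_0$ is not singular.
\end{proof}

\end{document}
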